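\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,a4wide}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Proj}{\mathcal{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Noncommutative ergodic inequalities along tempered sequences]
{Noncommutative maximal ergodic inequalities along tempered F{\o}lner sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

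\begin{abstract}
We extend Lindenstrauss's maximal and pointwise ergodic theorems to
semifinite von Neumann algebras, with no additional assumption on the
averaging sets. Let an amenable locally compact group act continuously on
$\M$ by trace-preserving automorphisms, and let $(F_n)$ be any tempered
F{\o}lner sequence. We prove that the averages
\[
A_nx=\frac1{m(F_n)}\int_{F_n}\alpha_sx\,dm(s)
\]
satisfy the weak $(1,1)$ maximal inequality, with a constant linear in the
temperedness constant, and the strong $(p,p)$ inequality for $p>1$. They
converge bilaterally almost uniformly on $L_p(\M)$ for $1\le p<2$, and almost
uniformly for $2\le p<\infty$. Earlier theorems required doubling balls or
specially selected F{\o}lner sequences. We also prove the maximal and
individual theorems, along the whole sequence, for uniformly bounded positive
actions on a single space $L_p(\M)$, $1<p<\infty$. The main tool is a random
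covering lemma in the lattice of projections.
\end{abstract}

\maketitle

\section{Introduction}

The question considered here is along which subsets of a group one may average
an action on a von Neumann algebra and still have an individual ergodic
theorem. For a single transformation, Lance \cite{Lan} proved such a theorem
for bounded elements and Yeadon \cite{Yea} for integrable ones. Junge and Xu
\cite{JX} found the maximal inequalities in $L_p$.

For measure spaces, the theory of amenable group actions passed through three
successively weaker conditions on the averaging sets. These are Calder\'on's
doubling condition \cite{Cal53}, Tempelman's regularity condition, and
Shulman's temperedness condition (see \cite{Tem} for the last two).
Lindenstrauss \cite{Lin} proved the weak type $(1,1)$ inequality and the
pointwise ergodic theorem in $L_1$ under the last of them.

On von Neumann algebras, the first stage was reached by Hong, Liao and Wang
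\cite{HLW}, who treated the balls of an invariant doubling metric. They left
the case of Tempelman's condition open \cite[Section~4.2]{HLW}. Cadilhac and
Wang \cite{CW} then showed that every second countable amenable group has some
F{\o}lner sequence along which the ergodic theorem holds. Their sequences must
be \emph{admissible}, that is, compatible with a filtration built from
quasi-tilings, a requirement which they describe as more restrictive than
temperedness. For unimodular groups, Chakraborty, Xia and Zacharias \cite{CXZ}
obtained good sequences by dominating the averages by those of one Markov
operator. Related results of Bikram, Hariharan, Kundu and Saha concern
state-preserving actions \cite{BGKS} and subsequences of Reiter sequences
\cite{BKGS}, again for suitably chosen averages. As explained in \cite{CW},
the obstacle to treating all tempered sequences has been the lack of a
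noncommutative covering lemma. We prove such a lemma and use it to obtain the
theorem under Lindenstrauss's hypothesis.

Let $G$ be a $\sigma$-compact locally compact group with right Haar measure
$m$. Let $I$ be an unbounded subset of $(0,\infty)$, usually $\mathbb N$ or
$(0,\infty)$, and let $(F_n)_{n\in I}$ be measurable subsets of $G$ with
$0<m(F_n)<\infty$. Given $C\ge1$, the family is \emph{$C$-tempered} if
\begin{equation}\label{eq:tempered}
m\Bigl(\bigcup_{k\in I,\ k<n}F_nF_k^{-1}\Bigr)\le C\,m(F_n),\qquad n\in I,
\end{equation}
where outer measure is used on the left if necessary. It is a
\emph{F{\o}lner family} if
\begin{equation}\label{eq:folner}
\lim_{n\to\infty}\frac{m(F_ns\bigtriangleup F_n)}{m(F_n)}=0,\qquad s\in G.
\end{equation}
The order of the factors in \eqref{eq:tempered} is opposite to that in
\cite{Lin}, where left Haar measure is used. Let $\M$ be a von Neumann algebra
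with a normal semifinite faithful trace $\tau$. For an action $\alpha$ of $G$
on $L_p(\M)$ we put
\begin{equation}\label{eq:An}
A_nx=\frac1{m(F_n)}\int_{F_n}\alpha_sx\,dm(s),\qquad x\in L_p(\M),\ n\in I,
\end{equation}
and we write $P$ for the ergodic projection onto the fixed points. Our first
main result is as follows.

\begin{thm}\label{thm:main}
Let $G$ be amenable, let $(F_n)_{n\in I}$ be $C$-tempered, and let $\alpha$ be
a w*-continuous action of $G$ on $\M$ by $\tau$-preserving automorphisms.
\begin{enumerate}
\item For every $x\in L_1^+(\M)$ and $\lambda>0$ there is a projection
$e\in\M$ such that
\[
\tau(1-e)\le\frac{48\,C}{\lambda}\norm{x}_1,\qquad
e(A_nx)e\le\lambda e,\quad n\in I.
\]
Moreover, $(A_n)_{n\in I}$ is of strong type $(p,p)$ for $1<p<\infty$.
\item Suppose that \eqref{eq:folner} also holds, and let $x\in L_p(\M)$. Then
$A_nx\to Px$ bilaterally almost uniformly if $1\le p<2$, and almost uniformly
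if $2\le p<\infty$.
\end{enumerate}
\end{thm}

The terminology is recalled in Definitions~\ref{def:type} and~\ref{def:au}.
The group need not be unimodular, and the sets need not be nested, symmetric
or compact. Doubling balls and Tempelman's sequences are tempered
(Example~\ref{ex:tempered}). Thus the theorem extends
\cite[Theorem~1.1]{HLW} and answers the question on Tempelman's condition
raised there. One qualification is needed: almost uniform convergence is
asserted in \cite{HLW} also for $p<2$. Hong and Ricard \cite{HR} have since
shown that it can fail in this range, and their construction applies to the
balls of $\mathbb Z$ (see Example~\ref{ex:HR}). So the distinction made in (2)
is necessary.

Our second main result concerns actions that are defined on only one
$L_p$-space.

\begin{thm}\label{thm:fixedp}
Let $G$ be amenable, let $(F_n)_{n\in I}$ be $C$-tempered, and let
$1<p<\infty$. Let $\alpha$ be a strongly continuous action of $G$ on $L_p(\M)$
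by positive operators, with $K=\sup_s\norm{\alpha_s}<\infty$.
\begin{enumerate}
\item $(A_n)_{n\in I}$ is of strong type $(p,p)$ with constant
$cK^2C^{1/p}\bigl(\frac p{p-1}\bigr)^2$, where $c$ is absolute.
\item Suppose that \eqref{eq:folner} also holds. Then $A_nx\to Px$ bilaterally
almost uniformly for every $x\in L_p(\M)$. If $p>2$, the convergence is almost
uniform.
\end{enumerate}
\end{thm}

Part (2) goes beyond \cite{HLW} already for doubling balls. For a general
doubling metric, the convergence in \cite[Section~6]{HLW} is obtained only
along a specially chosen lacunary sequence of radii.

The proofs have three ingredients.

(i) \emph{A random covering lemma for projections.} In
Theorem~\ref{thm:cover} we run through the averaging sets from the large ones
to the small ones and select some of them at random. This scheme is
Lindenstrauss's \cite{Lin}; see also Naor and Tao \cite{NT}. To each set we
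attach a spectral projection of a compressed average, as Cuculescu \cite{Cuc}
does for martingales. The new point is the choice of the compression. We
remove the \emph{join} of the projections attached to the previously selected
sets that meet the given one. Selected sets of different levels may then
overlap, but if they do, their projections are orthogonal. This orthogonality
replaces disjointness. No filtration or Markov operator is involved.

(ii) \emph{Transference of column estimates.} Calder\'on's transference
principle \cite{Cal68} was extended to the usual noncommutative maximal norm
in \cite{HLW}. Almost uniform convergence requires a one-sided norm. We
transfer this norm in Theorem~\ref{thm:transf}, by means of Kadison's
description of order isomorphisms.

(iii) \emph{Maximal inequalities for thin subsets.} If one integrates only
over a proportion $\eta$ of each $F_n$, then the strong type constant is
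$O(\eta^{1-1/p})$ (Theorem~\ref{thm:thin}). Applied to the boundaries of the
F{\o}lner sets, this gives convergence without a bound for the action on
$L_\infty$ and without a rate in \eqref{eq:folner}.

Since the constants are explicit, we also obtain a noncommutative form of the
Stein--Str\"omberg bound for arbitrary norms (Corollary~\ref{cor:SS}). We do
not address the square function estimates of \cite{CW} or the nontracial
setting of \cite{BGKS}.

Section~\ref{sec:prelim} fixes notation and states the results that we quote.
Section~\ref{sec:transf} deals with transference. The covering lemma and the
maximal inequalities are proved in Section~\ref{sec:max}, and the convergence
statements in Section~\ref{sec:ind}. The letter $c$ denotes absolute
constants.

\section{Preliminaries}\label{sec:prelim}

\subsection{Noncommutative $L_p$-spaces and maximal norms}

See \cite{PX} for the spaces $L_p(\M)$. We write $L_p^+(\M)$ for the positive
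cone, $\Proj(\M)$ for the lattice of projections, and $e^\perp=1-e$. An empty
join is $0$ and an empty meet is $1$. We shall often use the inequality
\begin{equation}\label{eq:join}
\tau\Bigl(\bigvee_ie_i\Bigr)\le\sum_i\tau(e_i),\qquad e_i\in\Proj(\M).
\end{equation}
If $(\Omega,\nu)$ is a finite measure space, $2\le p<\infty$, and
$h\in L_2(\Omega;L_p(\M))$ has self-adjoint values, then
\begin{equation}\label{eq:CS}
\Bigl(\int h\,d\nu\Bigr)^2\le\nu(\Omega)\int h^2\,d\nu,
\end{equation}
because the difference equals $\frac12\iint(h(s)-h(t))^2\,d\nu(s)\,d\nu(t)$.

For a family $(x_n)$ of self-adjoint elements of $L_p(\M)$ we set
\begin{align*}
\sN_p((x_n))&=\inf\{\norm{a}_p:a\in L_p^+(\M),\ -a\le x_n\le a
\text{ for all }n\},&&1<p<\infty,\\
\sN_p^c((x_n))&=\inf\{\norm{a}_p:a\in L_p^+(\M),\ x_n^2\le a^2
\text{ for all }n\},&&2<p<\infty.
\end{align*}
In either case we call $a$ a \emph{majorant} of the family. These are the
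usual descriptions, for self-adjoint families, of the norms of
$L_p(\M;\ell_\infty)$ and of the column space $L_p(\M;\ell_\infty^c)$; see
\cite{JX,DJ}. Both satisfy the triangle inequality. For $\sN_p^c$ this follows
from $(x+y)^2\le(1+t)x^2+(1+t^{-1})y^2$ by optimizing over $t>0$.

\begin{defn}\label{def:type}
A family $(S_n)$ of positive linear maps is of \emph{weak type $(1,1)$ with
constant $\beta$} if for all $x\in L_1^+(\M)$ and $\lambda>0$ some
$e\in\Proj(\M)$ satisfies $\tau(e^\perp)\le\beta\norm{x}_1/\lambda$ and
$e(S_nx)e\le\lambda e$ for all $n$. It is of \emph{strong type $(p,p)$ with
constant $\beta$} if $\sN_p((S_nx))\le\beta\norm{x}_p$ for all
$x\in L_p^+(\M)$.
\end{defn}

Since every element is a combination of four positive ones, strong type is the
same as boundedness from $L_p(\M)$ to $L_p(\M;\ell_\infty)$. We need the
following case of the Junge--Xu interpolation theorem.

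\begin{lem}[{\cite[Theorem~3.1]{JX}}]\label{lem:JX}
Let $(S_n)$ be a finite family of positive linear maps on $L_1(\M)+\M$.
Suppose that it is of weak type $(1,1)$ with constant $\beta_0$, and that
$\norm{S_nx}_\infty\le\beta_1\norm{x}_\infty$ for all $n$ and $x\in\M_+$. Then
for $1<p<\infty$ it is of strong type $(p,p)$ with constant
$c\,\beta_0^{1/p}\beta_1^{1-1/p}\bigl(\frac p{p-1}\bigr)^2$.
\end{lem}

The passage from finite to infinite families is a standard compactness
argument (compare \cite[Section~2.1]{HLW}). We include it to fix the
constants.

\begin{lem}\label{lem:compact}
Let $\Lambda$ be any index set and let $\beta,\lambda>0$.
\begin{enumerate}
\item Let $(x_i)_{i\in\Lambda}\subset L_1^+(\M)$. Suppose that for each finite
$J\subset\Lambda$ there is $e_J\in\Proj(\M)$ with $\tau(e_J^\perp)\le\beta$
and $e_Jx_ie_J\le\lambda e_J$ for $i\in J$. Then there is $e\in\Proj(\M)$ with
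$\tau(e^\perp)\le2\beta$ such that $exe\le4\lambda e$ for every $x$ in the
$L_1$-closure of $\{x_i:i\in\Lambda\}$.
\item Let $\sN$ be $\sN_p$ or $\sN_p^c$. Let $x_i^{(j)}$ be self-adjoint, with
$x_i^{(j)}\to x_i$ in $L_p(\M)$ as $j\to\infty$ for each $i\in\Lambda$. If
$\sN((x_i^{(j)})_{i\in J})\le\beta$ for all $j$ and all finite $J$, then
$\sN((x_i)_{i\in\Lambda})\le\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $u$ be the w*-limit of a subnet of $(e_J)$. Then $0\le u\le1$, and
$\tau(1-u)\le\beta$ by lower semicontinuity. Along the subnet,
$x_i^{1/2}e_J\to x_i^{1/2}u$ weakly in $L_2(\M)$. The set
$\{z\in L_2(\M):\norm{z}_\infty\le\lambda^{1/2}\}$ is weakly closed, so
$\norm{x_i^{1/2}u}_\infty\le\lambda^{1/2}$. Put $e=\chi_{[1/2,1]}(u)$. Then
$e^\perp\le2(1-u)$, and $e=uv$ with $\norm{v}_\infty\le2$. Hence
$\tau(e^\perp)\le2\beta$ and $\norm{ex_ie}_\infty\le4\lambda$. The last
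inequality is stable under limits in $L_1(\M)$.

(2) Fix $\varepsilon>0$ and choose majorants $a_{J,j}$ of norm at most
$\beta+\varepsilon$. Let $a$ be a weak cluster point of the net $(a_{J,j})$ in
$L_p(\M)$. In the column case, let instead $a^2$ be a weak cluster point of
$(a_{J,j}^2)$ in $L_{p/2}(\M)$. These spaces are reflexive and their positive
cones are weakly closed. So $a$ exists, has norm at most $\beta+\varepsilon$,
and is a majorant of $(x_i)$.
\end{proof}

\subsection{Amenable groups and their actions}\label{sub:groups}

Let $\Delta:G\to(0,\infty)$ be the homomorphism determined by
$m(sE)=\Delta(s)m(E)$. The image of $m$ under inversion is $\Delta^{-1}m$.
Therefore, for compact $E$, integrable $f$, and $s,t\in G$,
\begin{equation}\label{eq:haar}
\int_Ef(sr)\,dm(r)=\frac1{\Delta(s)}\int_{sE}f\,dm,\qquad
\int_G\frac{\chi_{rE}(t)}{\Delta(r)}\,dm(r)=\int_G\chi_E(rt)\,dm(r)=m(E).
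\end{equation}
We use amenability in the following form \cite{EG}. For every compact
$L\subset G$ and $\varepsilon>0$ there is a compact $\Phi\subset G$ of
positive measure with
\begin{equation}\label{eq:leptin}
m(\Phi L)\le(1+\varepsilon)m(\Phi).
\end{equation}
We note that a locally compact group carrying a F{\o}lner family is
automatically amenable and $\sigma$-compact.

We name the two kinds of actions that occur in the main theorems.
\begin{itemize}
\item[$(\mathbf A^p)$] $\alpha$ is a strongly continuous representation of $G$
by positive operators on $L_p(\M)$, and $K=\sup_s\norm{\alpha_s}<\infty$.
\item[$(\mathbf A')$] $\alpha$ is a w*-continuous action of $G$ on $\M$ by
$\tau$-preserving $*$-automorphisms.
\end{itemize}
An action satisfying $(\mathbf A')$ induces one satisfying $(\mathbf A^p)$,
with $K=1$, for each $1\le p<\infty$.

Assume $(\mathbf A^p)$ with $1<p<\infty$, and assume \eqref{eq:folner}. The
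mean ergodic theorem (see \cite[Section~2.2]{HLW}) states that
\begin{equation}\label{eq:split}
L_p(\M)=\{x:\alpha_sx=x\text{ for all }s\}\oplus
\overline{\operatorname{span}}\{y-\alpha_sy:y\in L_p(\M),\ s\in G\},
\end{equation}
and that $A_n$ converges strongly to the projection $P$ onto the first
summand. In particular, $P$ is positive. Under $(\mathbf A')$ the projections
for different $p$ agree on the intersections of their domains. In that case
$|\tau(yPx)|=\lim_n|\tau(yA_nx)|\le\norm{y}_\infty\norm{x}_1$ for
$x,y\in L_1(\M)\cap\M$. So $P$ also extends to a positive contraction of
$L_1(\M)$.

Finally, we put $\cN=L_\infty(G)\bar\otimes\M$, with the trace
$\int\otimes\,\tau$. For $p<\infty$ we identify $L_p(\cN)$ with the Bochner
space $L_p(G;L_p(\M))$. Right translations are trace-preserving automorphisms
of $\cN$.

\section{Transference of maximal norms}\label{sec:transf}

Let $(\phi_n)_{n\in I}$ be nonnegative functions in $L_1(G)$, and let $\alpha$
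satisfy $(\mathbf A^p)$. We compare the operators
\[
S_nx=\int_G\phi_n(t)\,\alpha_tx\,dm(t),\qquad
S_n'f(s)=\int_G\phi_n(t)f(st)\,dm(t),
\]
which act on $L_p(\M)$ and on $L_p(\cN)$ respectively.

\begin{thm}\label{thm:transf}
Let $G$ be amenable. Let $\sN=\sN_p$ with $1<p<\infty$, or $\sN=\sN_p^c$ with
$2<p<\infty$. Suppose that $\sN((S_n'f)_{n\in J})\le\beta\norm{f}_p$ for all
$f\in L_p^+(\cN)$ and all finite $J\subset I$. Then
\[
\sN((S_nx)_{n\in I})\le K^2\beta\norm{x}_p,\qquad x\in L_p^+(\M).
\]
\end{thm}

For $\sN_p$ this is \cite[Theorem~3.1]{HLW}. The same argument will work for
$\sN_p^c$ once we know that each $\alpha_s$ is bounded for that norm. For this
we use two theorems of Kadison. A unital linear order isomorphism between von
Neumann algebras is a Jordan $*$-isomorphism \cite{Kad52}, and such a map is
the direct sum of a $*$-isomorphism and a $*$-anti-isomorphism \cite{Kad51}.

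\begin{lem}\label{lem:column}
Let $2<p<\infty$, and let $T$ be a bounded linear bijection of $L_p(\M)$ such
that $T$ and $T^{-1}$ are positive. Then
$\sN_p^c((Tx_n))\le\norm{T}\,\sN_p^c((x_n))$ for every self-adjoint family
$(x_n)$.
\end{lem}

\begin{proof}
Let $0\ne a\in L_p^+(\M)$ satisfy $x_n^2\le a^2$ for all $n$. Put $k=Ta$ and
$t=\norm{T}$, and let $r,r'$ be the supports of $a,k$. The map
$z\mapsto a^{1/2}za^{1/2}$ is an order isomorphism from $r\M r$ onto the
linear span of the order interval $[0,a]$, and similarly for $k$. Since $T$
maps $[0,a]$ onto $[0,k]$, the formula
\[
T(a^{1/2}za^{1/2})=k^{1/2}\pi(z)k^{1/2}
\]
defines a unital order isomorphism $\pi:r\M r\to r'\M r'$. By Kadison's
theorems, $\tau\circ\pi^{-1}$ is a normal semifinite faithful trace on
$r'\M r'$. Hence it equals $\tau(h\,\cdot)$ for a positive nonsingular $h$
affiliated with the center of $r'\M r'$. Extend $\pi$ to measurable operators
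and set $Vy=h^{1/p}\pi(y)$. Then $V$ is a positive isometry of
$L_p(r\M r,\tau)$ onto $L_p(r'\M r',\tau)$. Put $l=Va$. As $h$ is central and
$\pi$ preserves order, squares and products of the form $yzy$, we have
\[
V(a^{1/2}za^{1/2})=l^{1/2}\pi(z)l^{1/2},\qquad (Vx_n)^2\le l^2.
\]
Here $Vx_n$ is defined because $|x_n|\le a$, by operator monotonicity of the
square root. In fact this gives $x_n=a^{1/2}z_na^{1/2}$ with $z_n\in r\M r$.

We claim that $k\le tl$. Let $q=\chi_{(0,\infty)}(k-tl)$ and
$y=a^{1/2}\pi^{-1}(q)a^{1/2}$. Then
\[
\norm{qkq}_p=\norm{k^{1/2}qk^{1/2}}_p=\norm{Ty}_p\le t\norm{Vy}_p
=t\norm{l^{1/2}ql^{1/2}}_p=\norm{t\,qlq}_p.
\]
On the other hand, $0\le t\,qlq\le qkq$. So these two elements and their
midpoint have the same norm, and by strict convexity they are equal. Thus
$(k-tl)_+=0$, which is the claim.

Consequently $k^{1/2}=wl^{1/2}$ for some $w\in\M$ with
$\norm{w}_\infty^2\le t$. It follows that $Tx_n=w(Vx_n)w^*$ and
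\[
(Tx_n)^2\le t\,w(Vx_n)^2w^*\le t\,wl^2w^*.
\]
The square root of the right-hand side has $L_p$-norm at most
$t\norm{l}_p=t\norm{a}_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transf}]
By Lemma~\ref{lem:compact}(2) it is enough to estimate
$\sN((S_nx)_{n\in J})$ for finite $J$. Let $\varepsilon>0$. Choose a compact
set $L$ with $\int_{G\setminus L}\phi_n\,dm\le\varepsilon$ for $n\in J$, and
then $\Phi$ as in \eqref{eq:leptin}. Put $f(t)=\chi_{\Phi L}(t)\alpha_tx$.
Then $\norm{f}_p\le Km(\Phi L)^{1/p}\norm{x}_p$ and
\begin{equation}\label{eq:error}
\norm{\alpha_sS_nx-S_n'f(s)}_p\le\varepsilon K\norm{x}_p,\qquad
s\in\Phi,\ n\in J.
\end{equation}
Take a majorant $a\in L_p^+(\cN)$ of $(S_n'f)_{n\in J}$ with
$\norm{a}_p\le(\beta+\varepsilon)\norm{f}_p$. For almost every $s$, the
element $a(s)$ is a majorant of $(S_n'f(s))_{n\in J}$. We can choose such an
$s$ in $\Phi$ with $\norm{a(s)}_p^p\le\norm{a}_p^p/m(\Phi)$. By
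\eqref{eq:error} and the triangle inequality,
\[
\sN((\alpha_sS_nx)_{n\in J})\le
\bigl((\beta+\varepsilon)(1+\varepsilon)^{1/p}+\varepsilon|J|\bigr)K\norm{x}_p.
\]
Applying $\alpha_{s^{-1}}$ increases $\sN$ by a factor of at most $K$. This
follows from positivity if $\sN=\sN_p$, and from Lemma~\ref{lem:column} if
$\sN=\sN_p^c$. Now let $\varepsilon\to0$.
\end{proof}

\section{Maximal inequalities: Covering approach}\label{sec:max}

We first prove a covering lemma for finitely many sets in a measure space. We
then apply it to functions on $G$, and finally to actions.

\subsection{A random covering lemma for projections}

Let $(X,\mu)$ be a $\sigma$-finite measure space and $\Lambda$ a finite set.
Suppose that each $i\in\Lambda$ has a \emph{level} $\ell(i)\in\mathbb R$, and
two measurable sets $U_i,B_i\subset X$ of finite measure, with $\mu(B_i)>0$.
One should think of $B_i$ as a ball and of $U_i$ as the set of points for
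which it serves as the averaging set. Put
\[
B_i^*=\bigcup\{U_j:\ell(j)<\ell(i),\ B_j\cap B_i\ne\emptyset\}.
\]

\begin{thm}\label{thm:cover}
Let $0<a\le b$, and assume that
\begin{align}
\sum_{i:\,\ell(i)=n}\frac{\mu(U_i)}{\mu(B_i)}\chi_{B_i}(t)&\le a
&&\text{for every level $n$ and every $t\in X$},\label{eq:C1}\\
\mu(B_i^*)&\le b\,\mu(B_i)&&\text{for every }i\in\Lambda.\label{eq:C2}
\end{align}
Let $f\in L_1(X;L_1(\M))$ be positive, let $\lambda>0$, and put
$f_i=\mu(B_i)^{-1}\int_{B_i}f\,d\mu$. Then there is a measurable function
$e:X\to\Proj(\M)$ with finitely many values such that
\[
e(s)f_ie(s)\le\lambda e(s),\qquad i\in\Lambda,\ s\in U_i,
\]
and
\[
\int_X\tau(e(s)^\perp)\,d\mu(s)\le\frac{(\sqrt a+\sqrt b)^2}{\lambda}\norm{f}_1.
\]
\end{thm}

\begin{proof}
Put $\delta=(ab)^{-1/2}$ and $\pi_i=\delta\mu(U_i)/\mu(B_i)$. Evaluating
\eqref{eq:C1} at a point of $B_i$ gives $\pi_i\le\delta a\le1$. Let
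$(\xi_i)_{i\in\Lambda}$ be independent $\{0,1\}$-valued random variables with
$\E\xi_i=\pi_i$. We call $i$ \emph{selected} if $\xi_i=1$. The probability
space is finite, so all expectations below are finite sums.

\emph{Step 1: the construction.} Starting from the highest level and going
down, define random projections by
\begin{equation}\label{eq:qg}
q_i=\bigvee\{g_j:\ell(j)>\ell(i),\ \xi_j=1,\ B_j\cap B_i\ne\emptyset\},\qquad
g_i=\chi_{(\lambda,\infty)}(q_i^\perp f_iq_i^\perp).
\end{equation}
They are defined whether or not $i$ is selected, and they depend only on the
variables $\xi_j$ with $\ell(j)>\ell(i)$. We have $g_i\le q_i^\perp$, so
$e_i=1-q_i-g_i$ is a projection. By the spectral theorem,
\begin{equation}\label{eq:spectral}
\lambda\tau(g_i)\le\tau(f_ig_i),\qquad e_if_ie_i\le\lambda e_i.
\end{equation}
Set $e(s)=\bigwedge\{e_i:s\in U_i\}$. For every outcome, this function is
measurable, has finitely many values, and satisfies the first conclusion. It
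remains to bound the expectation of $\int\tau(e(s)^\perp)\,d\mu(s)$. We do so
in terms of
\[
\Sigma=\sum_{i\in\Lambda}\mu(U_i)\,\E\tau(g_i).
\]

\emph{Step 2: the size of the exceptional projection.} By \eqref{eq:qg} and
the definition of $B_j^*$,
\[
e(s)^\perp=\bigvee\{g_i:s\in U_i\}\vee\bigvee\{g_j:\xi_j=1,\ s\in B_j^*\}.
\]
Apply \eqref{eq:join}, integrate, and use the independence of $\xi_j$ and
$g_j$. By \eqref{eq:C2} we obtain
\begin{equation}\label{eq:step2}
\E\int_X\tau(e(s)^\perp)\,d\mu(s)\le
\sum_{i}\bigl(\mu(U_i)+\pi_i\mu(B_i^*)\bigr)\E\tau(g_i)\le(1+\delta b)\Sigma.
\end{equation}

\emph{Step 3: bounded overlap.} We claim the operator inequality
\begin{equation}\label{eq:overlap}
\sum_{i\in\Lambda}\pi_i\chi_{B_i}(t)\,\E g_i\le(1+\delta a)1,\qquad t\in X.
\end{equation}
Fix $t$. For each level $n$, let
\[
\Lambda_n=\{i:\ell(i)=n,\ t\in B_i\},\qquad
Q_n=\bigvee\{g_i:i\in\Lambda_n,\ \xi_i=1\}.
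\]
Let $k<n$ and $i\in\Lambda_k$. Every $B_j$ with $j\in\Lambda_n$ meets $B_i$ at
$t$, so $Q_n\le q_i\le g_i^\perp$. Hence $Q_nQ_k=0$, and therefore
$\sum_nQ_n\le1$.

For $i\in\Lambda_n$ put $Z_i=\sum_{j\in\Lambda_n\setminus\{i\}}\xi_j$. Then
\begin{equation}\label{eq:mean}
\sum_{i\in\Lambda_n}\frac{\xi_i}{1+Z_i}\,g_i\le Q_n.
\end{equation}
Indeed, the left-hand side vanishes if no element of $\Lambda_n$ is selected.
Otherwise it is the arithmetic mean of the selected $g_i$, each of which lies
below $Q_n$. For fixed $i$, the variables $\xi_i$, $Z_i$ and $g_i$ depend on
disjoint sets of coordinates, so they are independent. Also
$\E Z_i\le\delta a$ by \eqref{eq:C1}, and Jensen's inequality gives
$\E[(1+Z_i)^{-1}]\ge(1+\delta a)^{-1}$. Taking expectations in
\eqref{eq:mean}, we find
\[
\sum_{i\in\Lambda_n}\pi_i\,\E g_i\le(1+\delta a)\,\E Q_n.
\]
Summing over $n$ proves \eqref{eq:overlap}.

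\emph{Step 4: conclusion.} Since $\delta\mu(U_i)=\pi_i\mu(B_i)$ and $f$ is
positive, \eqref{eq:spectral} and \eqref{eq:overlap} give
\[
\lambda\delta\,\Sigma\le\sum_i\pi_i\mu(B_i)\tau(f_i\,\E g_i)
=\int_X\tau\Bigl(f(t)\sum_i\pi_i\chi_{B_i}(t)\,\E g_i\Bigr)d\mu(t)
\le(1+\delta a)\norm{f}_1.
\]
Together with \eqref{eq:step2}, this yields
\[
\E\int_X\tau(e(s)^\perp)\,d\mu(s)
\le\frac{(1+\delta a)(1+\delta b)}{\delta\lambda}\norm{f}_1
=\frac{(\sqrt a+\sqrt b)^2}{\lambda}\norm{f}_1.
\]
At least one outcome satisfies the same bound.
\end{proof}

\subsection{Averages of operator-valued functions on groups}

From now on, $(F_n)_{n\in I}$ is $C$-tempered. Amenability is not needed in
this subsection.

\begin{thm}\label{thm:HL}
The operators
\[
A_n'f(s)=\frac1{m(F_n)}\int_{F_n}f(st)\,dm(t),\qquad f\in L_1(\cN),\ n\in I,
\]
form a family of weak type $(1,1)$ with constant $40\,C$.
\end{thm}

We deduce this from a local statement, which will also be used for actions.

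\begin{prop}\label{prop:local}
Let $J\subset I$ be finite, and let $\Phi\subset G$ and $E_n\subset F_n$
$(n\in J)$ be compact. For $f\in L_1^+(\cN)$ and $\lambda>0$ there is a Borel
function $e:G\to\Proj(\M)$ with finitely many values such that
$\int_G\tau(e(s)^\perp)\,dm(s)\le5C\norm{f}_1/\lambda$ and
\[
e(s)\Bigl(\frac1{m(F_n)}\int_{E_n}f(st)\,dm(t)\Bigr)e(s)\le\lambda e(s),
\qquad s\in\Phi,\ n\in J.
\]
\end{prop}

\begin{proof}
Let $\rho=21/20$, so that $4\rho^3\le5$. Enlarging $E_n$ strengthens the
conclusion. By inner regularity we may thus assume that
$m(F_n)\le\rho\,m(E_n)$. The sets $H_n=\bigcup_{k\in J,\,k<n}E_nE_k^{-1}$ are
compact, and $m(H_n)\le\rho Cm(E_n)$ by \eqref{eq:tempered}. By compactness
and outer regularity, the identity has a compact neighborhood $W$ such that
\[
m(WE_n)\le\rho\,m(E_n),\qquad m(WH_nW)\le\rho^2Cm(E_n),\qquad n\in J.
\]
Choose a finite partition $\mathcal U$ of $\Phi$ into nonempty Borel sets $U$
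with $\overline U^{-1}\overline U\subset W$. We apply Theorem~\ref{thm:cover}
on $(G,m)$, with $\Lambda=J\times\mathcal U$ and
\[
\ell(i)=n,\qquad U_i=U,\qquad B_i=\overline UE_n\qquad\text{for }i=(n,U).
\]
Observe that
\begin{equation}\label{eq:sandwich}
sE_n\subset B_{(n,U)}\subset sWE_n,\qquad s\in U.
\end{equation}

By \eqref{eq:sandwich} and \eqref{eq:haar}, for $n\in J$ and $t\in G$,
\[
\sum_{U\in\mathcal U}\frac{m(U)}{m(B_{(n,U)})}\chi_{B_{(n,U)}}(t)
\le\int_G\frac{\chi_{sWE_n}(t)}{\Delta(s)m(E_n)}\,dm(s)
=\frac{m(WE_n)}{m(E_n)}\le\rho.
\]
So \eqref{eq:C1} holds with $a=\rho$. Next, fix $i=(n,U)$ and $s\in U$.
Suppose that $k<n$ and that $B_{(k,U')}$ meets $B_i$. Then some
$u'\in\overline{U'}$ belongs to $\overline UE_nE_k^{-1}\subset sWH_n$, and so
$U'\subset u'W\subset sWH_nW$. Hence
\[
m(B_i^*)\le\Delta(s)m(WH_nW)\le\rho^2Cm(sE_n)\le\rho^2Cm(B_i).
\]
This is \eqref{eq:C2} with $b=\rho^2C$.

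Let $e$ be given by Theorem~\ref{thm:cover}, with $\lambda/\rho$ in place of
$\lambda$. The trace estimate holds because
$\rho(\sqrt a+\sqrt b)^2\le4\rho^3C\le5C$. Finally, for $s\in U$, the
positivity of $f$ together with \eqref{eq:haar} and \eqref{eq:sandwich} gives
\[
\frac1{m(F_n)}\int_{E_n}f(st)\,dm(t)\le\frac1{m(sE_n)}\int_{sE_n}f\,dm
\le\rho f_{(n,U)}.
\]
Compressing by $e(s)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HL}]
Given $f\in L_1^+(\cN)$, consider all functions
\[
s\mapsto\frac{\chi_\Phi(s)}{m(F_n)}\int_Ef(st)\,dm(t),
\]
where $n\in I$ and the sets $E\subset F_n$ and $\Phi\subset G$ are compact.
Their closure in $L_1(\cN)$ contains every $A_n'f$. For finitely many of them,
take the union of the sets $\Phi$ and, for each $n$, the union of the sets
$E$. Proposition~\ref{prop:local} at height $\lambda/4$ then verifies the
hypothesis of Lemma~\ref{lem:compact}(1) in $\cN$, with
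$\beta=20C\norm{f}_1/\lambda$. That lemma gives the result.
\end{proof}

\subsection{Maximal ergodic inequalities}

Now let $G$ be amenable. We prove the strong type inequality in the more
general form needed in Section~\ref{sec:ind}. The case $D_n=F_n$, $\eta=1$ is
Theorem~\ref{thm:fixedp}(1).

\begin{thm}\label{thm:thin}
Let $1<p<\infty$ and let $\alpha$ satisfy $(\mathbf A^p)$. Let $\eta>0$, and
let $D_n\subset F_n$ be measurable sets, possibly empty, with
$m(D_n)\le\eta\,m(F_n)$. Put
\[
S_nx=\frac1{m(F_n)}\int_{D_n}\alpha_sx\,dm(s).
\]
Then for $x\in L_p^+(\M)$,
\begin{align*}
\sN_p((S_nx)_{n\in I})
&\le cK^2\Bigl(\frac p{p-1}\Bigr)^2C^{1/p}\eta^{1-1/p}\norm{x}_p,\\
\sN_p^c((S_nx)_{n\in I})
&\le cK^2\,\frac p{p-2}\,C^{1/p}\eta^{1-1/p}\norm{x}_p\qquad\text{if }p>2.
\end{align*}
\end{thm}

\begin{proof}
Let $S_n'$ be as in Section~\ref{sec:transf}, with
$\phi_n=\chi_{D_n}/m(F_n)$, and let $J\subset I$ be finite. For $f\ge0$ we
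have $0\le S_n'f\le A_n'f$. So $(S_n')$ is of weak type $(1,1)$ with constant
$40C$, by Theorem~\ref{thm:HL}. Also, each $S_n'$ has norm at most $\eta$ on
$\cN$. By Lemma~\ref{lem:JX}, for $1<q<\infty$,
\begin{equation}\label{eq:thin}
\sN_q((S_n'f)_{n\in J})\le
c\Bigl(\frac q{q-1}\Bigr)^2C^{1/q}\eta^{1-1/q}\norm{f}_q,\qquad f\in L_q^+(\cN).
\end{equation}
If $p>2$ and $f\in L_p^+(\cN)$, then $(S_n'f)^2\le\eta\,S_n'(f^2)$ by
\eqref{eq:CS}. Applying \eqref{eq:thin} to $f^2$ with $q=p/2$, we get
\[
\sN_p^c((S_n'f)_{n\in J})
\le\eta^{1/2}\,\sN_{p/2}\bigl((S_n'(f^2))_{n\in J}\bigr)^{1/2}
\le c\,\frac p{p-2}\,C^{1/p}\eta^{1-1/p}\norm{f}_p.
\]
Theorem~\ref{thm:transf}, applied to this estimate and to \eqref{eq:thin} with
$q=p$, gives the two assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
The strong type inequality has just been proved. For the weak type inequality
we transfer as in \cite[Section~3.2]{HLW}. Let $x\in L_1^+(\M)$ and
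$\lambda>0$. For compact $E\subset F_n$ put
$x_{n,E}=m(F_n)^{-1}\int_E\alpha_tx\,dm(t)$. These elements increase with $E$,
and their $L_1$-closure contains every $A_nx$.

Let $J\subset I$ be finite and let $E_n\subset F_n$ be compact for $n\in J$.
Put $L=\bigcup_{n\in J}E_n$, and choose $\Phi$ by \eqref{eq:leptin} with
$m(\Phi L)\le\frac65m(\Phi)$. The function $f(t)=\chi_{\Phi L}(t)\alpha_tx$
satisfies $\norm{f}_1=m(\Phi L)\norm{x}_1$ and
\[
\frac1{m(F_n)}\int_{E_n}f(st)\,dm(t)=\alpha_s(x_{n,E_n}),\qquad
s\in\Phi,\ n\in J.
\]
Apply Proposition~\ref{prop:local} at height $\lambda/4$, and choose
$s\in\Phi$ at which $\tau(e(s)^\perp)$ is smallest. The projection
$e'=\alpha_{s^{-1}}(e(s))$ satisfies
\[
\tau(1-e')\le\frac{20C\norm{f}_1}{\lambda\,m(\Phi)}
\le\frac{24C}\lambda\norm{x}_1,\qquad
e'x_{n,E_n}e'\le\frac\lambda4e',\quad n\in J.
\]
Lemma~\ref{lem:compact}(1), applied to the family $(x_{n,E})$, gives the
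required projection.
\end{proof}

\begin{example}\label{ex:tempered}
The following families are tempered.
\begin{enumerate}
\item Let $d$ be a left invariant metric on $G$ whose balls
$B_r=\{s:d(1_G,s)\le r\}$ are measurable and of finite positive measure. Then
$B_rB_{r'}^{-1}\subset B_{r+r'}$. If $m(B_{2r})\le Cm(B_r)$ for all $r$, it
follows that $(B_r)_{r>0}$ is $C$-tempered. This is the setting of \cite{HLW},
and it includes the word balls in groups of polynomial growth.
\item An increasing family that satisfies Tempelman's condition is
$C$-tempered. With our conventions, the condition reads
$m(F_nF_n^{-1})\le Cm(F_n)$.
\item In $\mathbb Z$, let $F_n=\{(n+1)!,\dots,(n+1)!+n!\}$. Since
$F_k\subset[0,2\,n!]$ for $k<n$, this is a $3$-tempered F{\o}lner sequence. Its
terms occupy a vanishing proportion of the balls about $0$ that contain them.
\item Let $(F_n)_{n\ge1}$ be compact sets with
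$\limsup_nm(F_nL)/m(F_n)\le1$ for each compact $L$. Then a subsequence is
$2$-tempered \cite{Lin}. One chooses $n_j$ inductively, with
$L=\bigcup_{i<j}F_{n_i}^{-1}$.
\end{enumerate}
\end{example}

For the balls of a norm on $\mathbb R^\nu$, the doubling constant is $2^\nu$.
The next result replaces this exponential dependence by the order
$\nu\log\nu$ found by Stein and Str\"omberg \cite{SS} for scalar functions.
The reduction to tempered families is taken from \cite{NT}. For Euclidean
balls, the operator-valued problem was studied in \cite{Hon}.

\begin{cor}\label{cor:SS}
Let $\alpha$ satisfy $(\mathbf A')$, and let $B_r$ be the balls of a left
invariant metric, assumed measurable and of finite positive measure. Suppose
that $\nu\ge2$ and that $m(B_{(1+1/\nu)r})\le Cm(B_r)$ for all $r>0$. Then the
averages $(A_r)_{r>0}$ over these balls are of weak type $(1,1)$ with constant
$c\,C^2\nu\log\nu$. In particular, the constant is at most $c\,\nu\log\nu$ for
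every norm on $G=\mathbb R^\nu$.
\end{cor}

\begin{proof}
Let $\theta=1+1/\nu$ and $L=\lceil\log\nu/\log\theta\rceil\le c\,\nu\log\nu$.
For $0\le l<L$ put $I_l=\{\theta^{l+jL}:j\in\mathbb Z\}$. If $r'<r$ belong to
$I_l$, then $r'\le r/\nu$, so $B_rB_{r'}^{-1}\subset B_{\theta r}$. Thus
$(B_r)_{r\in I_l}$ is $C$-tempered. Apply Theorem~\ref{thm:main}(1) to each of
these $L$ families at height $\lambda/C$, and let $e$ be the meet of the
resulting projections. Then $\tau(e^\perp)\le48C^2L\norm{x}_1/\lambda$. For
each $r>0$ there is $r'\in\bigcup_lI_l$ with $r\le r'\le\theta r$. Since
$A_rx\le CA_{r'}x$ for $x\ge0$, we get $e(A_rx)e\le\lambda e$. On
$\mathbb R^\nu$ we may take $C=(1+1/\nu)^\nu\le3$.
\end{proof}

\section{Individual ergodic theorems}\label{sec:ind}

In this section $(F_n)_{n\in I}$ is a $C$-tempered F{\o}lner family. We use
the modes of convergence of \cite{Lan,Yea}.

\begin{defn}\label{def:au}
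Let $x_n,x\in L_p(\M)$. We say that $x_n\to x$ \emph{bilaterally almost
uniformly} (b.a.u.) if there are projections $e$ with $\tau(e^\perp)$
arbitrarily small and $\lim_{n\to\infty}\norm{e(x_n-x)e}_\infty=0$. If the same
holds with $\norm{(x_n-x)e}_\infty$ in place of $\norm{e(x_n-x)e}_\infty$, we
say that $x_n\to x$ \emph{almost uniformly} (a.u.).
\end{defn}

Both notions are stable under linear combinations, so it suffices to treat
self-adjoint $x$. We first show convergence in the maximal norms.

\begin{prop}\label{prop:tail}
Let $\alpha$ satisfy $(\mathbf A^p)$. Let $\sN=\sN_p$ with $1<p<\infty$, or
$\sN=\sN_p^c$ with $2<p<\infty$. Then for every self-adjoint $x\in L_p(\M)$,
\[
\omega(x)\coloneqq\lim_{r\to\infty}\sN\bigl((A_nx-Px)_{n\ge r}\bigr)=0.
\]
\end{prop}

\begin{proof}
Apply Theorem~\ref{thm:thin}, with $D_n=F_n$, to the positive and negative
parts of $x$. This shows that $\omega$ is a continuous seminorm on the
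self-adjoint part of $L_p(\M)$. It vanishes on fixed points. Taking real parts
in \eqref{eq:split}, we see that it remains to treat $x=y-\alpha_sy$, where
$y\in L_p^+(\M)$ and $s\in G$. In this case $Px=0$, and the right invariance
of $m$ gives
\[
A_nx=\frac1{m(F_n)}\int_{F_n\setminus F_ns}\alpha_ty\,dm(t)
-\frac1{m(F_n)}\int_{F_n\setminus F_ns^{-1}}\alpha_t(\alpha_sy)\,dm(t).
\]
Let $\eta>0$. By \eqref{eq:folner} there is $r$ such that, for $n\ge r$, both
domains of integration have measure at most $\eta\,m(F_n)$. Apply
Theorem~\ref{thm:thin} to each of the two terms, with $D_n=\emptyset$ for
$n<r$. We obtain $\omega(x)\le\gamma\,\eta^{1-1/p}\norm{y}_p$, where $\gamma$
depends only on $p$, $K$ and $C$. Since $\eta$ is arbitrary, $\omega(x)=0$.
\end{proof}

The passage to almost uniform convergence is the usual one \cite{DJ,JX}.

\begin{proof}[Proof of Theorem~\ref{thm:fixedp}(2)]
Let $x=x^*$ and $\varepsilon>0$. Take $\sN=\sN_p$ if $p\le2$, and
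$\sN=\sN_p^c$ if $p>2$. By Proposition~\ref{prop:tail}, for each $k\ge1$ there
are $r_k$ and a majorant $a_k$ of $(A_nx-Px)_{n\ge r_k}$ with
$\norm{a_k}_p^p\le\varepsilon2^{-k}k^{-p}$. Put
$e=\bigwedge_k\chi_{[0,1/k]}(a_k)$. Chebyshev's inequality and \eqref{eq:join}
give $\tau(e^\perp)\le\varepsilon$. Let $n\ge r_k$. In the first case,
\[
\norm{e(A_nx-Px)e}_\infty\le\norm{ea_ke}_\infty\le1/k.
\]
In the second case,
\[
\norm{(A_nx-Px)e}_\infty\le\norm{a_ke}_\infty\le1/k.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
By Theorem~\ref{thm:fixedp}, only the cases $p=1$ and $p=2$ remain. Write
$[z]_e=\norm{eze}_\infty$ if $p=1$, and $[z]_e=\norm{ze}_\infty$ if $p=2$. We
claim that for $z=z^*\in L_p(\M)$ and $\lambda>0$ there is a projection $e$
with
\begin{equation}\label{eq:equi}
\tau(e^\perp)\le49C\lambda^{-p}\norm{z}_p^p,\qquad
\sup_{n\in I}\,[A_nz-Pz]_e\le2\lambda.
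\end{equation}
Indeed, $-A_n|z|\le A_nz\le A_n|z|$ if $p=1$, and $(A_nz)^2\le A_n(z^2)$ by
\eqref{eq:CS} if $p=2$. Apply Theorem~\ref{thm:main}(1) to $|z|^p$ at height
$\lambda^p$. The meet of the resulting projection with
$\chi_{[0,\lambda]}(|Pz|)$ satisfies \eqref{eq:equi}.

Now let $x=x^*\in L_p(\M)$ and $\varepsilon>0$. For $k\ge1$ choose
$x_k=x_k^*\in L_1(\M)\cap\M$ with
$49Ck^p\norm{x-x_k}_p^p\le\varepsilon2^{-k-1}$. Let $e_k$ be given by
\eqref{eq:equi} for $z=x-x_k$ and $\lambda=1/k$. Since $x_k\in L_3(\M)$,
Theorem~\ref{thm:fixedp} provides a projection $e_k'$ with
$\tau(1-e_k')\le\varepsilon2^{-k-1}$ and
$\lim_n\norm{(A_nx_k-Px_k)e_k'}_\infty=0$. Put
$e=\bigwedge_k(e_k\wedge e_k')$. Then $\tau(e^\perp)\le\varepsilon$, and
$\limsup_n[A_nx-Px]_e\le2/k$ for every $k$.
\end{proof}

Finally, b.a.u.\ cannot be replaced by a.u.\ when $p<2$. Hong and Ricard
\cite[Section~6]{HR} proved this for the averages of an automorphism over
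$\{0,\dots,n-1\}$. For comparison with \cite{HLW}, we record a semifinite
variant of their example for symmetric intervals.

\begin{example}\label{ex:HR}
Let $\M$ be the direct sum of the matrix algebras $M_L$, $L=2,4,8,\dots$, and
let $\tau$ be the sum of their normalized traces. On the block $M_L$, put
$R=L^2$ and $\theta_j=R^{-2j}$. Let $T$ act on this block as conjugation by
$\operatorname{diag}(\exp(\mathrm i\theta_j))_{j\le L}$, and let $x$ have all
its entries in this block equal to $L^{-1/2}$. Then
$\norm{x}_p^p=\sum_LL^{p/2-1}<\infty$ for $p<2$.

The average $A_n=(2n+1)^{-1}\sum_{|k|\le n}T^k$ multiplies the $(i,j)$ entry
by $d_n(\theta_i-\theta_j)$, where $d_n$ is the normalized Dirichlet kernel.
We have $|d_n(\theta)-1|\le n|\theta|$ and $|d_n(\theta)|\le\pi/(2n|\theta|)$
for $0<|\theta|\le\pi$. For $n_l=R^{2l-1}$, the multiplier is therefore within
$\pi/R$ of $1$ if $i=j$ or $i,j\ge l$, and within $\pi/R$ of $0$ otherwise.
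Let $(\delta_i)$ be the standard basis and $v_l=\sum_{i>l}\delta_i$. For
$l<L$, the block of $A_{n_l}x-A_{n_{l+1}}x$ in $M_L$ is then within
$2\pi L^{-3/2}$, in operator norm, of
$L^{-1/2}(\delta_lv_l^*+v_l\delta_l^*)$.

Let $e=(e_L)$ be a projection with $\tau(e^\perp)\le1/4$. For each $L$ there
is $l\le L/2$ with $\norm{e_L\delta_l}^2\ge1/2$. Since $v_l\perp\delta_l$ and
$\norm{v_l}^2\ge L/2$, we get
\[
\norm{(A_{n_l}x-A_{n_{l+1}}x)e}_\infty\ge\tfrac12-2\pi L^{-3/2}.
\]
As $n_l\ge L^2$ and $L$ is arbitrarily large, $(A_nx)$ does not converge a.u.
\end{example}

\begin{rem}
Our proof of a.u.\ convergence for $p=2$ uses the weak type $(1,1)$ inequality
for the action. It does not decide whether the convergence in
Theorem~\ref{thm:fixedp}(2) is almost uniform for an action defined on
$L_2(\M)$ alone.
\end{rem}

\end{document}
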